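\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}

\begin{document}
\title[The conformal spectrum of the sphere]{The conformal spectrum of the sphere\\ for a range of GJMS operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda_k^s(\mS^n)$ be the infimum of the $k$-th eigenvalue of the GJMS operator of real order $2s$ among unit-volume metrics conformal to the round one. When $n-2s\le 2$ and $\frac n6\le s\le \frac n4$, we prove that $\Lambda_k^s(\mS^n)=k^{2s/n}\Lambda_1^s(\mS^n)$ for every $k$, and that no extremal exists for $k\ge2$. This gives the sharp Cwikel--Lieb--Rozenblum inequality for an interval of fractional orders in each of the dimensions $1,2,3$, and for the Laplacian in dimension $4$. The proof uses the complete Pick property of the Green's function to turn the $k$-th eigenvalue into a multiple first eigenvalue. This step is valid at every order with $n-2s\le2$. For the conformal Laplacian in dimensions $n\ge5$ we prove that the round metric is a strict local minimiser, up to conformal maps and scaling, of the last eigenvalue of every spherical harmonic level. This is the local form of a conjecture of Glaser, Grosse and Martin.
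\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{Conformal eigenvalues of the sphere}
Let $(\mS^n,g_0)$ be the round sphere, of volume $\omega_n$, and let $0<s<\frac n2$. The operator $P^s_{g_0}$ acts on spherical harmonics of degree $\ell$ by the factor $\Gamma(\ell+\frac n2+s)/\Gamma(\ell+\frac n2-s)$. It is the GJMS operator if $s$ is an integer, and its fractional analogue \cite{GZ} otherwise. By conformal covariance, the eigenvalues $\lambda_k(h)$ of $P^s_h$, for $h=\beta^{1/s}g_0$, are those of the problem $P^s_{g_0}u=\lambda\beta u$. The $k$-th \emph{conformal eigenvalue} is
\[
\Lambda_k^s(\mS^n)=\inf_{h\in[g_0]}\lambda_k(h)\Vol(\mS^n,h)^{\frac{2s}n}.
\]
It is \emph{attained} if some nonzero $\beta\ge0$ in $L^{n/2s}(\mS^n)$ realises this value. The first one is the sharp Sobolev constant \cite{Lieb83}:
\[
\Lambda_1^s(\mS^n)=\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}\,\omega_n^{\frac{2s}n}.
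\]

These invariants were introduced for $s=1$ by Ammann and Humbert \cite{AH}. Humbert, Petrides and Premoselli \cite{HPP1} showed, for integer $s$, that they are the thresholds which govern the existence of extremal metrics on every closed manifold. They proved that $\Lambda_2^s(\mS^n)=2^{2s/n}\Lambda_1^s(\mS^n)$ is not attained, and that some $\Lambda_k^s(\mS^n)$ with $k\ge3$ is attained if $n\ge2s+5$. They left open the problem of finding all the attained indices. For $s=1$ they later obtained $\Lambda_k^1(\mS^n)\ge e^{-1}k^{2/n}\Lambda_1^1(\mS^n)$, and pointed out that the limit of $k^{-2/n}\Lambda_k^1(\mS^n)$ is unknown \cite{HPP2}.

That limit is determined by the best constant in the Cwikel--Lieb--Rozenblum (CLR) inequality; see \cite{FGL,HPP2}, and \cite{LZ} for fractional orders. Lieb and Thirring \cite{LT} conjectured that in low dimensions this best constant is the Sobolev one. Glaser, Grosse and Martin \cite{GGM} verified this for radial potentials in $\R^4$ and disproved it for $n\ge7$. Their counterexamples come from the higher eigenvalues of the round metric, which they conjectured to give the best constant in general. For eigenvalue moments of positive order, the Lieb--Thirring conjecture has recently been settled on the line \cite{RS,OAI}, and for small moments in the plane \cite{FI}.

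\subsection{Statement of the main results}
The main result concerns the range
\begin{equation}\label{range}
n-2s\le2\qquad\text{and}\qquad \frac n6\le s\le\frac n4 .
\end{equation}
Explicitly, $s\in[\frac16,\frac14]$ if $n=1$, $s\in[\frac13,\frac12]$ if $n=2$, $s\in[\frac12,\frac34]$ if $n=3$, and $s=1$ if $n=4$.

\begin{theo}\label{main}
Assume \eqref{range}. For every $k\ge1$,
\[
\Lambda_k^s(\mS^n)=k^{\frac{2s}n}\Lambda_1^s(\mS^n),
\]
and $\Lambda_k^s(\mS^n)$ is attained if and only if $k=1$.
\end{theo}

Thus $k$ equal round spheres are optimal, as they are for the maximisation of Laplace eigenvalues on $\mS^2$ \cite{KNPP}. The proof also applies to operator-valued potentials.

\begin{corol}\label{CLR}
Assume \eqref{range}. Let $V$ be a measurable map from $\R^n$ to the nonnegative compact operators on a separable Hilbert space. The number of negative eigenvalues of $(-\Delta)^s-V$ is at most
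\[
\Lambda_1^s(\mS^n)^{-\frac n{2s}}\int_{\R^n}\tr V^{\frac n{2s}}\,dx .
\]
The constant is optimal, already for scalar $V$.
\end{corol}

For $n=4$ the constant is $\frac3{32\pi^2}$, three times the semiclassical one; see \cite{HKRV} for the earlier bounds.

\subsection{Further results}
Most of the proof only uses $n-2s\le2$. It therefore applies to the GJMS operator of highest order below $n$, in every dimension. Let $A=P^s_{g_0}/P^s_{g_0}(1)$. In Section \ref{tech} we define a number $M_k(p)$, the least mass of an operator-valued weight carrying $k$ states. It satisfies
\begin{equation}\label{relax}
\big(\Lambda_k^s(\mS^n)/\Lambda_1^s(\mS^n)\big)^{\frac n{2s}}\ge\limsup_{p\downarrow n/2s}M_k(p).
\end{equation}

\begin{theo}\label{reduction}
Assume $0<n-2s\le2$. Let $k\ge1$, $p>\frac n{2s}$ and $m=\frac{p+1}{p-1}$. For some $r\le k$ there is a smooth map $Y$ from $\mS^n$ to the positive definite $r\times r$ matrices such that
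\begin{equation}\label{LE}
AY=Y^m,
\end{equation}
and such that the weight $Y^{m-1}$ is a minimiser for $M_k(p)$.
\end{theo}

The condition $n-2s\le2$ marks a real threshold. The $(n+2)$-th eigenvalue of the round metric beats $n+2$ spheres as soon as $\big(\frac{n+2s}{n-2s}\big)^{n/2s}<n+2$. For any fixed value of $n-2s$ larger than $2$, this happens when $n$ is large.

For $s=1$, we show that the higher round levels are local minimisers in all dimensions beyond this threshold. Let $N_L$ be the dimension of the space of spherical harmonics of degree at most $L$.

\begin{theo}\label{local}
Let $s=1$, $n\ge5$ and $L\ge0$. There is $\ve>0$ such that, if $\|\beta-1\|_{L^\infty}\le\ve$ and $h=\beta g_0$, then
\[
\lambda_{N_L}(h)\Vol(\mS^n,h)^{\frac2n}\ge\Big(L+\frac n2\Big)\Big(L+\frac n2-1\Big)\omega_n^{\frac2n}.
\]
Equality holds only if $h$ is round.
\end{theo}

In particular, all the potentials of \cite{GGM} are locally optimal when $n\ge5$.

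These results fall short of a complete answer to the question of \cite{HPP1}. The only integer order in \eqref{range} is $s=1$, with $n=4$. For the other pairs with $n-2s\le2$ we prove only the reduction to \eqref{LE}. The global conjecture of \cite{GGM} for $n\ge5$ is not settled here.

\subsection{Strategy of proof and outline of the paper}
We enlarge the class of conformal factors to operator-valued weights, as is customary for Lieb--Thirring inequalities since \cite{LW}. A weight can then be conjugated by a field of contractions without increasing its mass. This multiplies the Green's function by a positive definite kernel, an operation that appears in \cite{HLT}.

If $n-2s\le2$, the Green's function is a complete Pick kernel \cite{AM}. In Section \ref{ground} we use this to lower the first $k-1$ eigenvalues of the inverse problem until they all equal the $k$-th. The idea is modelled on the theorems of Adamyan--Arov--Krein \cite{AAK} and Fisher--Micchelli \cite{FM}. The tool is the Beurling theorem in Fock space \cite{Po,MT}, of which we reprove the part we need.

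In Section \ref{variational} we minimise the mass at a subcritical exponent, following the scheme of \cite{HPP1}. A Perron--Frobenius argument then produces the positive solution of \eqref{LE}.

In Section \ref{liouville} we show that this solution is constant. We combine moving planes \cite{GNN,JW} with a null-vector condition in the sense of Hamilton \cite{Ha}. This is where the second half of \eqref{range} is needed.

Section \ref{proofs} concludes the proof of Theorem \ref{main}. Section \ref{locsec}, which is independent of the rest, proves Theorem \ref{local}.

\section{Technical results}\label{tech}

\subsection{Operator-valued weights}
Integrals on $\mS^n$ are taken with respect to the invariant probability measure. We set
\[
\alpha=\frac{n-2s}2,\qquad p_*=\frac n{2s},\qquad 2^*=\frac{2n}{n-2s},\qquad m_*=2^*-1 .
\]
The inverse $G$ of $A$ is given, for some $c>0$, by
\[
Gf(x)=c\int(1-x\cdot y)^{-\alpha}f(y)\,dy,\qquad G1=1 .
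\]
By \cite{Lieb83}, $\|u\|_{2^*}^2\le\langle u,Au\rangle$ and $\langle f,Gf\rangle\le\|f\|_{(2^*)'}^2$. Since $|Gf|\le G|f|$, these inequalities also hold for functions with values in a Hilbert space.

Let $\cH$ be a separable real Hilbert space, and let $H^s$ be the space of $\cH$-valued functions with norm $\langle u,Au\rangle^{1/2}$. For $p\ge p_*$, a \emph{weight} $V\in\cA_p$ is a measurable map from $\mS^n$ to the nonnegative compact operators on $\cH$ such that
\[
\|V\|_p^p=\int\tr V^p<\infty .
\]
The space $\cH$ may vary with $V$, and can always be embedded in $\ell^2$.

The operator $u\mapsto G(Vu)$ is self-adjoint and nonnegative on $H^s$, with norm at most $\|V\|_p$. It is compact, because bounded weights acting on a fixed finite-dimensional subspace are dense in $\cA_p$. Let $\mu_1(V)\ge\mu_2(V)\ge\cdots$ be its eigenvalues. They are continuous in $V$. If $V=BB^*$, the nonzero ones are also the nonzero eigenvalues of $B^*GB$ on $L^2$. We define
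\[
M_k(p)=\inf\big\{\|V\|_p^p:\ V\in\cA_p,\ \mu_k(V)\ge1\big\}.
\]
A constant projection of rank $k$ shows that $M_k(p)\le k$. For a scalar weight $\beta$ and $h=\beta^{1/s}g_0$,
\begin{equation}\label{dictionary}
\lambda_k(h)\Vol(\mS^n,h)^{\frac{2s}n}=\Lambda_1^s(\mS^n)\,\frac{\|\beta\|_{p_*}}{\mu_k(\beta)} .
\end{equation}
Applied to smooth $\beta$, this gives \eqref{relax}.

A \emph{twist} of $V$ is a weight $TVT^*$, where $T(x):\cH\to\cH'$ is a weakly measurable field of contractions. Twisting increases neither $\|V\|_p$ nor the rank of $V(x)$. A twist of a twist is a twist.

We will also use the stereographic projection $\pi$. Let $w=(1+|x|^2)^{-\alpha}$ on $\R^n$. There is $c_0>0$ such that
\begin{equation}\label{stereo}
(-\Delta)^s\big(w\,f\circ\pi^{-1}\big)=c_0\,w^{m_*}(Af)\circ\pi^{-1}.
\end{equation}

\subsection{A matrix inequality}
For a symmetric matrix $D$ we write $D=D_+-D_-$ with $D_\pm\ge0$ and $D_+D_-=0$. We denote by $|D|$ the Hilbert--Schmidt norm and by $\|D\|$ the operator norm.

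\begin{lemme}\label{null}
Let $2\le m\le3$, let $a,b$ be positive definite matrices, and let $D=a-b$.
\begin{enumerate}
\item If $D\ge0$ and $De=0$, then $\langle e,(a^m-b^m)e\rangle\ge0$.
\item In general, $\tr D_-(a^m-b^m)\ge-m(\|a\|+\|b\|)^{m-1}|D_-|^2$.
\end{enumerate}
\end{lemme}

\begin{proof}
In (1) we have $ae=be$, so $\langle e,(a^m-b^m)e\rangle=\langle be,(a^{m-2}-b^{m-2})be\rangle$. This is nonnegative because $t^{m-2}$ is operator monotone.

For (2), let $\tilde a=b+D_+=a+D_-$. By (1), applied to $\tilde a$, $b$ and the eigenvectors of $D_-$ with nonzero eigenvalue, $\tr D_-(\tilde a^m-b^m)\ge0$. Moreover $\|\tilde a\|\le\|a\|+\|b\|$, and therefore $|a^m-\tilde a^m|\le m(\|a\|+\|b\|)^{m-1}|D_-|$.
\end{proof}

\section{Reduction to the first eigenvalue}\label{ground}

Throughout this section $n-2s\le2$, that is $\alpha\le1$, and $p\ge p_*$.

\begin{prop}\label{twist}
If $V\in\cA_p$ and $\mu_k(V)=1$, then $V$ has a twist $V'$ with $\mu_1(V')=\mu_k(V')=1$.
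\end{prop}

The proof iterates the following lemma. Let $S=V^{1/2}GV^{1/2}$, acting on $L^2(\mS^n;\cH)$, and let $E=\ker(S-1)$.

\begin{lemme}\label{beurling}
There is a field of contractions $T$ such that $S'=V^{1/2}T^*GTV^{1/2}$ satisfies $S'\le1$ and $S'\psi=\psi$ for all $\psi\in E$.
\end{lemme}

\begin{proof}
\textbf{Step 1: the Fock space.} Since $\alpha\le1$, the Taylor coefficients of $1-(1-t)^\alpha$ are nonnegative and sum to $1$. Hence there are countably many real functions $b_i$ on $\mS^n$ with
\[
B(x,y):=\sum_ib_i(x)b_i(y)=1-(1-x\cdot y)^\alpha,\qquad\sum_ib_i^2=1 .
\]
For a word $\omega=i_1\cdots i_j$, let $|\omega|=j$ and $b_\omega=b_{i_1}\cdots b_{i_j}$. The empty word is allowed. Let $\mathcal F$ be the space of square-summable families $(g_\omega)$ in $\cH$. Let $R_i$ be the shift which puts $g_\omega$ at the place $i\omega$, and let $R_\omega=R_{i_1}\cdots R_{i_j}$. The $R_i$ are isometries with mutually orthogonal ranges.

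For $f\in L^{(2^*)'}(\mS^n;\cH)$ set $(\mathcal If)_\omega=\sqrt c\int b_\omega f$. For $0<\rho<1$,
\[
\sum_\omega\rho^{2|\omega|}|(\mathcal If)_\omega|^2=c\iint\frac{\langle f(x),f(y)\rangle}{1-\rho^2B(x,y)} .
\]
As $1-\rho^2B\ge\rho^2(1-B)$, dominated convergence gives
\begin{equation}\label{isom}
\|\mathcal If\|^2=\langle f,Gf\rangle .
\end{equation}
Also $R_i^*\mathcal If=\mathcal I(b_if)$. Thus $J=\mathcal IV^{1/2}$ satisfies $J^*J=S$ and $J^*R_i=b_iJ^*$.

\textbf{Step 2: an invariant subspace.} Let $\mathcal M_0$ be the span of the vectors $R_\omega J\psi$ with $\psi\in E$, and let $\Pi$ be the orthogonal projection onto its closure. We claim that $\|J^*g\|\le\|g\|$ for $g\in\mathcal M_0$.

We argue by induction on the length of the words involved. Write $g=J\psi+\sum_iR_ig_i$, a finite sum in which $\psi\in E$ and the $g_i\in\mathcal M_0$ involve shorter words. Let $\chi=\sum_ib_iJ^*g_i$. Since $J^*J\psi=\psi$,
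\[
J^*g=\psi+\chi,\qquad\|g\|^2=\|\psi\|^2+2\langle\psi,\chi\rangle+\sum_i\|g_i\|^2 .
\]
The pointwise Cauchy--Schwarz inequality and the induction hypothesis give $\|\chi\|^2\le\sum\|J^*g_i\|^2\le\sum\|g_i\|^2$. This proves the claim.

It follows that $J^*\Pi J\le1$. Since $\Pi J\psi=J\psi$ for $\psi\in E$, we also have $J^*\Pi J\psi=\psi$. It remains to show that $J^*\Pi J$ has the required form.

\textbf{Step 3: the field $T$.} The range of $\Pi$ is invariant under each $R_i$, so $Q=\Pi-\sum_iR_i\Pi R_i^*$ is an orthogonal projection. Since $\sum_{|\omega|=j}R_\omega R_\omega^*\to0$ strongly as $j\to\infty$, we have $\Pi=\sum_\omega R_\omega QR_\omega^*$. Hence
\begin{equation}\label{wold}
\|\Pi\mathcal If\|^2=\sum_\omega\|Q\mathcal I(b_\omega f)\|^2 .
\end{equation}

For $\xi\in\cH$ let $\kappa_\rho(x)\xi=(\rho^{|\omega|}b_\omega(x)\xi)_\omega$. This vector has squared norm $|\xi|^2/(1-\rho^2)$, and $R_i^*$ multiplies it by $\rho b_i(x)$. Therefore
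\[
\|Q\kappa_\rho(x)\xi\|^2=(1-\rho^2)\|\Pi\kappa_\rho(x)\xi\|^2\le|\xi|^2 .
\]
Along a sequence $\rho\to1$, the contractions $Q\kappa_\rho(x)$ converge weak-$*$ to a field of contractions $T(x):\cH\to\mathcal F$. As $\sqrt c\int\kappa_\rho f\to\mathcal If$, we get $Q\mathcal If=\sqrt c\int Tf$.

Now \eqref{wold}, together with \eqref{isom} applied to $Tf$, gives $\|\Pi\mathcal If\|^2=\langle Tf,GTf\rangle$. That is, $J^*\Pi J=V^{1/2}T^*GTV^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twist}]
Let $j$ be the number of eigenvalues of $S$ larger than $1$, so that $j<k\le j+\dim E$. If $j=0$ we are done.

Otherwise, let $V_\theta$ be the twist of $V$ by $\sqrt{1-\theta}\,\mathrm{Id}\oplus\sqrt\theta\,T$, for $0\le\theta\le1$. Its nonzero eigenvalues are those of $S_\theta=(1-\theta)S+\theta S'$. Since $\mu_j(V_0)>1\ge\mu_j(V_1)$, there is a least $\theta_0$ with $\mu_j(V_{\theta_0})=1$.

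For $\theta<\theta_0$, the operator $S_\theta$ has at least $j$ eigenvalues larger than $1$ and equals the identity on $E$. Hence $\mu_k(V_\theta)\ge1$. By continuity, $1\le\mu_k(V_{\theta_0})\le\mu_j(V_{\theta_0})=1$. Thus $\mu_k(V_{\theta_0})=1$, and $V_{\theta_0}$ has fewer than $j$ eigenvalues larger than $1$. We conclude by induction on $j$.
\end{proof}

\section{Variational theory: proof of Theorem \ref{reduction}}\label{variational}

We view a $k$-tuple of $\cH$-valued functions as a map $U(x):\R^k\to\cH$. Pairings of such maps are taken in the Hilbert--Schmidt sense.

\begin{prop}\label{exist}
If $p>p_*$, then $M_k(p)$ is attained.
\end{prop}

\begin{proof}
Let $(V_j)$ be a minimising sequence, and let $U_j$ consist of the first $k$ eigenfunctions of $V_j$, orthonormal in $H^s$. Then $\int U_j^*V_jU_j\ge I$.

The map $\xi\mapsto U_j^*\xi$ from $\cH$ to $X=H^s(\mS^n;\R^k)$ has squared Hilbert--Schmidt norm $k$. We compress $V_j$ to the orthogonal complement of its kernel and choose a basis of singular vectors. We may thus assume that $\cH=\ell^2$, and that the rows $U_j^1,U_j^2,\dots$ are orthogonal in $X$ with $\|U_j^i\|_X^2\le k/i$.

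Let $d_\ell$ be the dimension of the subspace of $X$ spanned by harmonics of degree at most $\ell$. Let $A_{\ell}$ be the eigenvalue of $A$ in degree $\ell$. Bessel's inequality gives
\[
\sum_{i>R}\|U_j^i\|_{L^2}^2\le\frac{k\,d_\ell}R+\frac k{A_{\ell+1}} .
\]
This tail is therefore small for large $R$, uniformly in $j$. By Rellich's theorem, a subsequence of $(U_j)$ converges to some $U$ weakly in $H^s$ and strongly in $L^2$. Since $2p'<2^*$, it also converges in $L^{2p'}$.

We may assume that $V_j\rightharpoonup V$ in the reflexive space with norm $\|\cdot\|_p$. Then $\|V\|_p^p\le M_k(p)$ and $\int U^*VU\ge I\ge\int U^*AU$. By the min-max principle, $\mu_k(V)\ge1$.
\end{proof}

\begin{prop}\label{EL}
Let $p\ge p_*$ and $m=\frac{p+1}{p-1}$. Let $V$ be a minimiser for $M_k(p)$ with $\mu_1(V)=\mu_k(V)=1$. Then $Y=V^{\frac{p-1}2}$ satisfies $Y=G(Y^m)$. Moreover $\ker Y(x)$ is almost everywhere equal to a fixed subspace, of codimension $r$ with $1\le r\le k$.
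\end{prop}

\begin{proof}
Let $U$ consist of $k$ eigenfunctions with eigenvalue $1$, orthonormal in $H^s$, and let $F=VU$. Then $U=GF$ and $\int U^*F=I$.

\textbf{Step 1: first variation.} For a weight $W$ on $\cH$ with $\|W\|_p\le\|V\|_p$ and a field of contractions $T$, consider the symmetric matrix
\[
Z(W,T)=\int U^*WU+\int(TF)^*G(TF)-2I .
\]
We claim that it is never positive definite. Set
\[
T_\ve=\sqrt{1-\ve}\,\mathrm{Id}\oplus\sqrt\ve\,T,\qquad V_\ve=T_\ve\big((1-\ve)V+\ve W\big)T_\ve^*,\qquad U_\ve=G(T_\ve F).
\]
Then $\|V_\ve\|_p\le\|V\|_p$ and $T_\ve^*U_\ve=U+\ve(T^*GTF-U)$. Expanding in $\ve$,
\[
\int U_\ve^*V_\ve U_\ve-\int U_\ve^*AU_\ve=\ve Z(W,T)+O(\ve^2).
\]
If $Z(W,T)$ were positive definite, we would have $\mu_k(V_\ve)>1$ for small $\ve$. A multiple of $V_\ve$ would then contradict the minimality of $V$.

The set of the matrices $Z(W,T)$ is convex, as one sees by using $\sqrt\theta\,T_1\oplus\sqrt{1-\theta}\,T_2$. We separate it from the cone of positive definite matrices. This gives a nonzero matrix $\gamma\ge0$ with $\tr\gamma Z(W,T)\le0$ for all $W,T$.

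Taking $T=\mathrm{Id}$, we see that $V$ maximises $W\mapsto\int\tr(WU\gamma U^*)$ among weights of norm at most $\|V\|_p$. By the equality case in H\"older's inequality, $U\gamma U^*$ is a positive multiple of $V^{p-1}$. We scale $\gamma$ so that this multiple is $1$, and we replace $U,F$ by $U\gamma^{1/2},F\gamma^{1/2}$. With $M=\|V\|_p^p$ we now have
\[
UU^*=V^{p-1},\qquad U=GF,\qquad\langle F,GF\rangle=M .
\]
Taking $W=V$ gives
\begin{equation}\label{Topt}
\langle TF,GTF\rangle\le M\qquad\text{for every field of contractions }T .
\end{equation}

\textbf{Step 2: positivity.} Let $H=(FF^*)^{1/2}=V^{\frac{p+1}2}$ and $H'=(F^*F)^{1/2}$. By the polar decomposition, $H'=TF$ for a field of partial isometries $T$. So $\langle H',GH'\rangle\le M$ by \eqref{Topt}. Since $\mu_1(V)=1$, we also have
\[
\langle H,GH\rangle=\langle V^{p/2},V^{1/2}GV^{1/2}\,V^{p/2}\rangle\le M .
\]
The finite-rank operators
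\[
\mathcal B_\pm(x)=\begin{pmatrix}H(x)&\pm F(x)\\ \pm F(x)^*&H'(x)\end{pmatrix}
\]
are nonnegative, so $\tr\mathcal B_+(x)\mathcal B_-(y)\ge0$. On the other hand, the integral of this trace against the positive kernel of $G$ equals
\[
\langle H,GH\rangle+\langle H',GH'\rangle-2\langle F,GF\rangle\le0 .
\]
Hence $\mathcal B_+(x)\mathcal B_-(y)=0$ for almost every $(x,y)$. The upper left block of this identity reads
\[
H(x)H(y)=F(x)F(y)^* .
\]
We integrate it against $G(z,x)G(z,y)$, where $G(\cdot,\cdot)$ is the kernel of $G$. This gives $(GH)(z)^2=U(z)U(z)^*=V(z)^{p-1}$ for almost every $z$. As $GH\ge0$, we obtain $GH=Y$. Since $H=Y^m$, this is the required equation.

Finally, $\ker(GH)(z)=\ker\int H$, because $H\ge0$ and the kernel of $G$ is positive. The rank of $Y$ is that of $UU^*$, which is at most $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
By Proposition \ref{exist} there is a minimiser, and by scaling it satisfies $\mu_k=1$. By Proposition \ref{twist} we may assume that $\mu_1=\mu_k=1$. Proposition \ref{EL} then gives a solution $Y\in L^{m+1}$ of $Y=G(Y^m)$, which we regard as an $r\times r$ matrix. The minimiser is $V=Y^{m-1}$.

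If $Y\in L^t$ with $t\ge m+1$, the Hardy--Littlewood--Sobolev inequality lowers $1/t$ by $\frac{2s}n-\frac{m-1}t\ge\frac1{p_*}-\frac1p>0$. After finitely many steps $Y$ is bounded, hence H\"older continuous. The kernel of $G$ is bounded below, so $Y$ is uniformly positive definite. Thus $Y^m$ is as regular as $Y$, and elliptic regularity shows that $Y$ is smooth.
\end{proof}

\section{A Liouville theorem for matrix-valued solutions}\label{liouville}

\begin{prop}\label{rigid}
Let $s\le1$, $2\le m\le3$ and $m<m_*$. The only smooth positive definite solution of $AY=Y^m$ on $\mS^n$ is $Y=I$.
\end{prop}

\begin{proof}
Let $u=w\,Y\circ\pi^{-1}$ and $\delta=m_*-m>0$. By \eqref{stereo},
\[
(-\Delta)^su=c_0w^\delta u^m\quad\text{in }\R^n,\qquad C^{-1}wI\le u\le CwI,\qquad u\in\dot H^s .
\]
For $\tau\ge0$ let $\Sigma_\tau=\{x_1>\tau\}$, let $x^\tau$ be the reflection of $x$ in $\partial\Sigma_\tau$, and write $f_\tau(x)=f(x^\tau)$. In $\Sigma_\tau$ we have $w_\tau\ge w$, with strict inequality if $\tau>0$. The function $D=u_\tau-u$ is odd under the reflection, and
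\begin{equation}\label{diff}
(-\Delta)^sD=c_0(w_\tau^\delta-w^\delta)u_\tau^m+c_0w^\delta(u_\tau^m-u^m).
\end{equation}
Let $\Omega_\tau=\{x\in\Sigma_\tau:D_-(x)\ne0\}$.

\textbf{Step 1:} \emph{there is $\ve_0>0$, independent of $\tau$, such that $\int_{\Omega_\tau}w^{2^*}dx<\ve_0$ implies $\Omega_\tau=\emptyset$.}

Let $\cE$ be the scalar product of $\dot H^s$, and let $\Phi_\pm$ be the odd extensions of $D_\pm|_{\Sigma_\tau}$. Thus $D=\Phi_+-\Phi_-$.

Suppose first that $s<1$, and let $j(x,y)=|x-y|^{-n-2s}$. For odd $\Phi,\Psi$, the quantity $\cE(\Phi,\Psi)$ is a positive multiple of
\[
\iint_{\Sigma_\tau^2}\Big[\big(j(x,y)-j(x,y^\tau)\big)\langle\Phi(x)-\Phi(y),\Psi(x)-\Psi(y)\rangle+4j(x,y^\tau)\langle\Phi(x),\Psi(x)\rangle\Big],
\]
and $j(x,y)\ge j(x,y^\tau)$ on $\Sigma_\tau^2$. The maps $D\mapsto D_\pm$ are $1$-Lipschitz for $|\cdot|$, so $\Phi_\pm\in\dot H^s$. Moreover $\langle D_+(x),D_-(x)\rangle=0$ and $\langle D_+(x),D_-(y)\rangle\ge0$. Hence $\cE(\Phi_+,\Phi_-)\le0$. If $s=1$, the same two facts give the same conclusion by difference quotients.

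We test \eqref{diff} against $\Phi_-$ and use Lemma \ref{null}(2):
\[
\cE(\Phi_-,\Phi_-)\le-\cE(D,\Phi_-)\le C\int_{\Omega_\tau}w^\delta(w+w_\tau)^{m-1}|D_-|^2dx .
\]
On $\Omega_\tau$ the inequality $u_\tau\ge u$ fails, which forces $w_\tau\le Cw$. The coefficient on the right is thus at most $Cw^{m_*-1}$. By the H\"older and Sobolev inequalities,
\[
\cE(\Phi_-,\Phi_-)\le C\Big(\int_{\Omega_\tau}w^{2^*}dx\Big)^{\frac{2s}n}\cE(\Phi_-,\Phi_-).
\]
This proves Step 1.

\textbf{Step 2:} \emph{if $\tau>0$ and $\Omega_\tau=\emptyset$, then $D$ is positive definite in $\Sigma_\tau$.}

Suppose that $D(x_0)e=0$ for some $x_0\in\Sigma_\tau$ and $e\ne0$. The odd function $d=\langle e,De\rangle$ is nonnegative in $\Sigma_\tau$ and vanishes at $x_0$. Hence $(-\Delta)^sd(x_0)\le0$. This is clear if $s=1$. If $s<1$, this value is a positive multiple of $-\int_{\Sigma_\tau}\big(j(x_0,y)-j(x_0,y^\tau)\big)d(y)\,dy$.

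On the other hand, \eqref{diff} and Lemma \ref{null}(1) give $(-\Delta)^sd(x_0)>0$, a contradiction.

\textbf{Step 3: conclusion.} By Step 1, $\Omega_\tau=\emptyset$ for large $\tau$. Let $\tau_0\ge0$ be the least number such that $\Omega_\tau=\emptyset$ for all $\tau\ge\tau_0$.

Suppose that $\tau_0>0$. By Step 2, the indicator function of $\Omega_\tau$ tends to $0$ almost everywhere as $\tau\uparrow\tau_0$. By dominated convergence and Step 1, $\Omega_\tau$ is empty for $\tau$ slightly smaller than $\tau_0$. This is a contradiction, so $\tau_0=0$.

Reversing the direction of $x_1$, we find that $u$ is even in $x_1$. The pole of $\pi$ and the direction are arbitrary, so $Y$ is invariant under every reflection of $\mS^n$. It is therefore constant, and $Y=Y^m$ gives $Y=I$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{CLR}}\label{proofs}

Assume \eqref{range}. Then $2\le p_*\le3$. Also $4s\le n\le2s+2$, so $s\le1$.

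\subsection{The lower bound}
We claim that
\begin{equation}\label{key}
k\,\mu_k(V)^{p_*}\le\|V\|_{p_*}^{p_*}\qquad\text{for all }V\in\cA_{p_*}\text{ and }k\ge1 .
\end{equation}
By density, it suffices to treat bounded weights on a finite-dimensional space.

Suppose first that $p_*<3$, and let $p_*<p\le3$. Then $m=\frac{p+1}{p-1}$ lies in $[2,3]$ and $m<m_*$. By Theorem \ref{reduction} and Proposition \ref{rigid}, $M_k(p)$ is attained by the constant identity matrix of some size $r$. For this weight the eigenvalue $1$ is the largest and has multiplicity $r$. Hence $M_k(p)=r\ge k$. By scaling, $k\mu_k(V)^p\le\|V\|_p^p$ for every $V\in\cA_p$. Letting $p\downarrow p_*$ gives \eqref{key}.

If $p_*=3$, we apply \eqref{key} at orders $s'\downarrow s$, which still satisfy \eqref{range}. The eigenvalues of $G$ are continuous in $s'$, and they tend to $0$ at high degree uniformly for $s'\ge s$. So $G$ converges in operator norm on $L^2$, and \eqref{key} passes to the limit.

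By \eqref{dictionary}, it follows that $\Lambda_k^s(\mS^n)\ge k^{2s/n}\Lambda_1^s(\mS^n)$.

\subsection{The Euclidean inequality and the upper bound}
Let $\beta_0=c_0w^{m_*-1}$. Then $(-\Delta)^sw=\beta_0w$ and $\int_{\R^n}\beta_0^{p_*}dx=\Lambda_1^s(\mS^n)^{p_*}$. A potential $V$ on $\R^n$ corresponds to the weight $\tilde V=(V/\beta_0)\circ\pi$, and
\[
\|\tilde V\|_{p_*}^{p_*}=\Lambda_1^s(\mS^n)^{-p_*}\int_{\R^n}\tr V^{p_*}dx .
\]
By \eqref{stereo} and the min-max principle, $(-\Delta)^s-V$ has as many negative eigenvalues as there are indices $j$ with $\mu_j(\tilde V)>1$. So \eqref{key} gives the inequality of Corollary \ref{CLR}. A complex Hilbert space may be viewed as a real one, which doubles both sides.

Now let $V$ be the sum of $k$ translates of $\beta_0$, and test with the corresponding translates of $w$. As the mutual distances tend to infinity, the cross terms tend to $0$. Hence $\liminf\mu_k(\tilde V)\ge1$ and $\|\tilde V\|_{p_*}^{p_*}\to k$. Smooth positive weights are dense among scalar weights, so \eqref{dictionary} gives $\Lambda_k^s(\mS^n)\le k^{2s/n}\Lambda_1^s(\mS^n)$. The case $k=1$ shows that the constant of Corollary \ref{CLR} is optimal.

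\subsection{Non-existence of extremals}
The round metric attains $\Lambda_1^s(\mS^n)$. Conversely, suppose that $\beta$ attains $\Lambda_k^s(\mS^n)$. We normalise it by $\mu_k(\beta)=1$, so that $\int\beta^{p_*}=k$. By \eqref{key}, $\beta$ is a minimiser for $M_k(p_*)=k$.

Proposition \ref{twist} gives a minimiser $V$, of rank at most one, with $\mu_1(V)=\mu_k(V)=1$. By Proposition \ref{EL}, $V=y^{m_*-1}e\otimes e$, where $e$ is a constant unit vector and $y\in L^{2^*}$ is a positive scalar solution of $y=G(y^{m_*})$.

By the classification theorem of \cite{CLO,Li}, every such $y$ is the image of the constant $1$ under a conformal map. In particular $\int y^{2^*}=1$. Since $\int y^{2^*}=\|V\|_{p_*}^{p_*}=k$, we get $k=1$. \qed

\section{Round metrics in dimensions $n\ge5$: proof of Theorem \ref{local}}\label{locsec}

Here $s=1$, $p=\frac n2$, $P=P^1_{g_0}$ and $\nu=2L+n-1$. Let $\Pi$ be the projection onto harmonics of degree $L$, on which $P$ equals $\lambda=\frac14(\nu^2-1)$. Let $\mathcal R$ be the inverse of $P-\lambda$ on $\ker\Pi$, extended by $0$. Let $Z_j(t)$ be the zonal harmonic of degree $j$, with $Z_j(1)=1$. We set
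\[
c_j=\big(\mathcal R(Z_LZ_j)\big)(1),\qquad w_j=\int Z_L^2Z_j .
\]

\begin{lemme}\label{coef}
We have $w_j>0$ for even $j\le2L$, and $c_1=\frac{n-2}{4\lambda}$. If $n\ge5$, the supremum of $c_j$ over all odd $j\ge3$ and all even $j>2L$ is smaller than $c_1$.
\end{lemme}

\begin{proof}
\textbf{Step 1: a recurrence.} On zonal functions, the nonnegative Laplacian is $\mathcal L=-(1-t^2)\partial_t^2+nt\partial_t$. Let $e=L(L+n-1)$, so that $P-\lambda=\mathcal L-e$. For a polynomial $H$ set
\[
h=tH-(1-t^2)H',\qquad f=\tfrac12\big((n-1)tH-h\big),\qquad\varphi=fZ_L-(1-t^2)HZ_L' .
\]
Differentiating and using $\mathcal LZ_L=eZ_L$, one finds $(\mathcal L-e)\varphi=(\mathcal Lf+2eh)Z_L$.

We take $H=Z_{j+1}$, for $j\ge-1$, so that $\varphi(1)=\frac{n-2}2$. The standard relations
\begin{align*}
(2j+n+1)\,tZ_{j+1}&=(j+n)Z_{j+2}+(j+1)Z_j,\\
(2j+n+1)(1-t^2)Z_{j+1}'&=(j+1)(j+n)(Z_j-Z_{j+2})
\end{align*}
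then give
\begin{equation}\label{telescope}
2(2j+n+1)(P-\lambda)\varphi=(a_jZ_{j+2}-a_j'Z_j)Z_L,
\end{equation}
where
\[
a_j=(j+2)(j+n)\big(\nu^2-(j+2)^2\big),\qquad a_j'=(j+1)(j+n-1)\big(\nu^2-(j+n-1)^2\big).
\]
Both coefficients are positive for $0\le j<2L$. Pairing \eqref{telescope} with $Z_L$ gives $a_jw_{j+2}=a_j'w_j$. This proves the first assertion.

If $j$ is odd, then $\Pi\varphi=0$ by parity. The same holds if $j>2L$, because $f$ is a combination of $Z_j$ and $Z_{j+2}$, while $Z_L^2$ and $(1-t^2)Z_LZ_L'$ have degrees at most $2L$ and $2L+1$. In both cases we apply $\mathcal R$ to \eqref{telescope} and evaluate at $t=1$:
\begin{equation}\label{rec}
a_jc_{j+2}-a_j'c_j=(n-2)(2j+n+1).
\end{equation}
For $j=-1$ this gives the value of $c_1$. Setting $d_j=c_1-c_j$, we rewrite \eqref{rec} as
\begin{equation}\label{rec2}
a_jd_{j+2}-a_j'd_j=c_1(n-4)(j+1)(j+n)(2j+n+1).
\end{equation}

\textbf{Step 2: signs.} Let $n\ge5$. Since $d_1=0$, \eqref{rec2} shows that $d_j>0$ for odd $j$ with $3\le j\le2L+1$.

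Now let $j\ge2L+2$. The product $Z_LZ_j$ is a positive definite zonal function equal to $1$ at $t=1$. It is therefore a convex combination of the $Z_\ell$ with $\ell\ge j-L$. Hence
\[
0<c_j\le\frac1{2(\nu+2)},\qquad c_j\to0\text{ as }j\to\infty .
\]
If $2L\le n-3$, then $\nu\le2(n-2)$, and this already gives $c_j<c_1$.

Otherwise $n\le2L+2\le j$. Note that $-a_j'\ge4(j+1)(\nu+1)(\nu+2)$. If $a_j\ge0$, then \eqref{rec} gives
\[
c_j\le\frac{3(n-2)}{4(\nu+1)(\nu+2)}<c_1 .
\]
If $a_j<0$, then \eqref{rec2} shows that $d_{j+2}>0$ implies $d_j>0$. We conclude by downward induction, since $d_j\to c_1>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Write $\beta=1+\phi$. Dilations and conformal diffeomorphisms move the constant weight, to first order, in the directions of the harmonics of degree $0$ and $1$. By the implicit function theorem, we may therefore assume that $\phi$ is orthogonal to these harmonics, and still small in $L^\infty$. We must show that $\mu=\lambda/\lambda_{N_L}(h)$ is smaller than $\|\beta\|_p$ unless $\phi=0$.

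The number $\mu$ is the least eigenvalue of $K=\lambda P^{-1/2}\beta P^{-1/2}$ in the cluster near $1$. We take the Schur complement of $K$ on the range of $\Pi$, and use $\|\phi\Pi\|\le C\|\phi\|_2$. This gives
\[
\mu-1=\min\operatorname{spec}\big(\Pi\phi\Pi+\lambda\,\Pi\phi\mathcal R\phi\Pi\big)+O\big(\|\phi\|_\infty\|\phi\|_2^2\big),
\]
where the spectrum is taken on the range of $\Pi$.

Let $\phi_j$ be the component of $\phi$ of degree $j$, and let $d$ be the rank of $\Pi$. By the addition formula and the Funk--Hecke formula,
\[
\tr\Pi\phi\Pi=0,\qquad|\Pi\phi\Pi|^2=d^2\sum_jw_j\|\phi_j\|_2^2,\qquad\frac1d\tr\Pi\phi\mathcal R\phi\Pi=\sum_jc_j\|\phi_j\|_2^2 .
\]
Let $\phi^e=\phi_2+\phi_4+\dots+\phi_{2L}$. By Lemma \ref{coef}, the traceless matrix $\Pi\phi\Pi$ has an eigenvalue at most $-c'\|\phi^e\|_2$, for some $c'>0$. Assume $\phi\ne0$ and fix a large constant $C_1$.

If $\|\phi^e\|_2\ge C_1\|\phi\|_2^2$, then $\mu<1\le\|\beta\|_p$.

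Otherwise $\|\phi^e\|_2^2=o(\|\phi\|_2^2)$ as $\|\phi\|_\infty\to0$. We bound the least eigenvalue by the mean of the eigenvalues and use Lemma \ref{coef}. For some $\eta>0$ independent of $\phi$,
\[
\mu\le1+\Big(\frac{n-2}4-\eta+o(1)\Big)\|\phi\|_2^2,\qquad\text{while}\qquad\|\beta\|_p=1+\Big(\frac{n-2}4+o(1)\Big)\|\phi\|_2^2 .
\]
Again $\mu<\|\beta\|_p$ when $\ve$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAK} V. M. Adamyan, D. Z. Arov, M. G. Krein, \emph{Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur--Takagi problem}, Math. USSR Sb. 15 (1971).
\bibitem{AM} J. Agler, J. E. McCarthy, \emph{Complete Nevanlinna--Pick kernels}, J. Funct. Anal. 175 (2000).
\bibitem{AH} B. Ammann, E. Humbert, \emph{The second Yamabe invariant}, J. Funct. Anal. 235 (2006).
\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006).
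\bibitem{FM} S. D. Fisher, C. A. Micchelli, \emph{The $n$-width of sets of analytic functions}, Duke Math. J. 47 (1980).
\bibitem{FGL} R. L. Frank, D. Gontier, M. Lewin, \emph{Optimizers for the finite-rank Lieb--Thirring inequality}, arXiv:2109.05984.
\bibitem{FI} R. L. Frank, P. Ivanisvili, \emph{The sharp Lieb--Thirring inequality in two dimensions at small exponents}, arXiv:2612.36743.
\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979).
\bibitem{GGM} V. Glaser, H. Grosse, A. Martin, \emph{Bounds on the number of eigenvalues of the Schr\"odinger operator}, Comm. Math. Phys. 59 (1978).
\bibitem{GZ} C. R. Graham, M. Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. 152 (2003).
\bibitem{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
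\bibitem{HPP1} E. Humbert, R. Petrides, B. Premoselli, \emph{Extremising eigenvalues of the GJMS operators in a fixed conformal class}, arXiv:2505.08280.
\bibitem{HPP2} E. Humbert, R. Petrides, B. Premoselli, \emph{A Weyl law for conformal eigenvalues and Cwikel--Lieb--Rozenblum inequalities on manifolds}, arXiv:2612.12858.
\bibitem{HKRV} D. Hundertmark, P. Kunstmann, T. Ried, S. Vugalter, \emph{Cwikel's bound reloaded}, Invent. Math. 231 (2023).
\bibitem{HLT} D. Hundertmark, E. H. Lieb, L. E. Thomas, \emph{A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator}, Adv. Theor. Math. Phys. 2 (1998).
\bibitem{JW} S. Jarohs, T. Weth, \emph{Symmetry via antisymmetric maximum principles in nonlocal problems of variable order}, Ann. Mat. Pura Appl. 195 (2016).
\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. Penskoi, I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. 118 (2021).
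\bibitem{LW} A. Laptev, T. Weidl, \emph{Sharp Lieb--Thirring inequalities in high dimensions}, Acta Math. 184 (2000).
\bibitem{Li} Y. Y. Li, \emph{Remark on some conformally invariant integral equations: the method of moving spheres}, J. Eur. Math. Soc. 6 (2004).
\bibitem{LZ} Z. Li, X. Zeng, \emph{Critical optimizers for the finite-rank fractional Lieb--Thirring inequality}, arXiv:2610.41148.
\bibitem{Lieb83} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983).
\bibitem{LT} E. H. Lieb, W. Thirring, \emph{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, Studies in Mathematical Physics, Princeton, 1976.
\bibitem{MT} S. McCullough, T. T. Trent, \emph{Invariant subspaces and Nevanlinna--Pick kernels}, J. Funct. Anal. 178 (2000).
\bibitem{OAI} OpenAI, \emph{Sharp one-dimensional Lieb--Thirring constants}, preprint, 2026, github.com/openai/math.
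\bibitem{Po} G. Popescu, \emph{Characteristic functions for infinite sequences of noncommuting operators}, J. Operator Theory 22 (1989).
\bibitem{RS} L. Read, M. R. Schulz, \emph{The sharp one-dimensional Lieb--Thirring inequality for the sum of eigenvalues}, arXiv:2609.10478.
\end{thebibliography}
\end{document}
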